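\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\title{Ordinary and measurable colorings of spheres\\ of algebraic radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

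\begin{document}
\maketitle

\begin{abstract}
We prove that for every $n\geq3$ and every algebraic $r>1/2$ the unit-distance graph on the sphere $S^{n-1}(r)\subset\R^n$ has an optimal coloring with Lebesgue measurable color classes. Thus the recent transfer theorems for Euclidean spaces extend to these spheres, although the rotation group is not amenable.

It follows that every two-dimensional sphere of sufficiently large algebraic radius needs at least six colors, with no assumption on the color classes.
\end{abstract}

\section{Introduction}
Let $S^{n-1}(r)\subset\R^n$ be a sphere of radius $r>1/2$. A coloring of a sphere or of a Euclidean space is \emph{proper} if points at Euclidean distance one receive different colors. We write $\chi$ for the least number of colors in a proper coloring, and $\chi_m$ for the least number when the color classes must be Lebesgue measurable.

Lov\'asz~\cite{Lovasz} showed that $\chi(S^{n-1}(r))\geq n$. Cherkashin and Voronov~\cite{CV24,CV26}, extending work of Simmons~\cite{Simmons}, improved this to $n+1$ for all $n\geq3$, which is exact for small radii. For $n=3$, as far as we know, a lower bound above four was available only at two special radii, where Voronov, Neopryatnaya and Dergachev~\cite{VND} found $5$-chromatic graphs by computer. In contrast, Malen~\cite{Malen} proved that $\chi_m(S^2(r))\geq5$ for all but countably many $r>1/\sqrt3$.

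In Euclidean spaces the gap between $\chi$ and $\chi_m$ has recently been closed. OpenAI~\cite{OpenAI} transferred arbitrary colorings of the plane to measurable ones and deduced that $\chi(\R^2)\geq6$. Davies~\cite{Davies} and Koshelev, Kupavskii and Voronov~\cite{KKV} obtained $\chi=\chi_m$ in higher dimensions, and the hyperbolic plane is treated in~\cite{Hyp}. All these spaces have a transitive solvable group of isometries, over which a coloring can be averaged. On the sphere such averaging is ruled out by the Hausdorff paradox. Cherkashin and Voronov~\cite[\S6]{CV26} asked whether $\chi=\chi_m$ nevertheless holds on $S^{n-1}(r)$ for $n\geq3$. We prove that it does in every such dimension when the radius is algebraic.

\begin{theorem}\label{thm:main}
For every integer $n\geq3$ and every algebraic number $r>1/2$,
\[
\chi\bigl(S^{n-1}(r)\bigr)=\chi_m\bigl(S^{n-1}(r)\bigr).
\]
\end{theorem}

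Erd\H{o}s conjectured that $\chi(S^2(r))$ tends to $\chi(\R^2)$ as $r\to\infty$, see~\cite[\S1]{Malen}. Theorem~\ref{thm:main} gives the lower bound in this conjecture along algebraic radii.

\begin{corollary}\label{cor:large}
Let $n\geq3$. Then $\chi(S^{n-1}(r))\geq\chi(\R^{n-1})$ for all sufficiently large algebraic $r$. In particular,
\[
\chi\bigl(S^2(r)\bigr)\geq6
\]
for all sufficiently large algebraic $r$.
\end{corollary}

The next statement covers explicit radii, such as $r=1$. Its exception is necessary, since $\chi(S^2(1/\sqrt2))=4$~\cite{Simmons}.

\begin{corollary}\label{cor:five}
If $r^2$ is rational, $r^2>1/3$ and $r^2\neq1/2$, then $\chi(S^2(r))\geq5$.
\end{corollary}

We do not settle the question for transcendental radii. There we obtain the transfer only at the cost of one dimension.

\begin{corollary}\label{cor:all}
For every $n\geq4$ and every real $r>1/2$ we have $\chi(S^{n-1}(r))\geq\chi_m(S^{n-2}(r))$.
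\end{corollary}

From~\cite{OpenAI} we take the ideas of working with algebraic points and of separating continuous characters from discontinuous ones. We average only over rotations in one coordinate plane, and replace the missing invariance by an extremal argument. If there is no measurable $k$-coloring, then proper $k$-colorings satisfy certain finite linear inequalities, which we call tests. We choose a positive semidefinite kernel that does best on all tests, and a test on which it is nearly optimal. Every congruent copy of this test is then nearly optimal too. A copy and its mirror image are related by multiplication by the values of characters. Number theory lets us place the copy so that these values behave randomly, and then the two copies cannot both be nearly optimal.

\paragraph{Structure of the paper.}
Section~\ref{sec:tests} introduces tests. Section~\ref{sec:deep} constructs points on which continuous characters contribute nothing to a test. Section~\ref{sec:random} randomizes the remaining characters. Its main tools are Sun's structure theorem for multiplicative functions~\cite{Sun} and an ergodic theorem of Lagarias and Neshveyev~\cite{LN}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:mirror}, and the corollaries in Section~\ref{sec:radius}.

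\section{Finite tests for proper colorings}\label{sec:tests}
Put $S=S^{n-1}(1)$ and $a=1-1/(2r^2)\in(-1,1)$. After rescaling, $x,y\in S$ are adjacent when $\ip xy=a$. Let $\sigma$ be the invariant probability measure on $S$. A \emph{random edge} $(x_0,y_0)$ is the image of a fixed edge under a Haar random element of $\mathrm{SO}(n)$. Define an operator $A$ on $L^2(\sigma)$ by $\ip{Af}{f'}=\E f(x_0)f'(y_0)$ for real $f,f'$. It multiplies spherical harmonics of degree $j$ by the normalized Gegenbauer value $P_j(a)$, which tends to zero because $n\geq3$. Hence $A$ is compact. Separating the low degrees, for every $\eta>0$ we find $C_\eta\geq1$ such that
\begin{equation}\label{eq:compact}
\ip{Af}{f'}\leq\eta\|f\|_2\|f'\|_2+C_\eta\|f\|_1\|f'\|_1 .
\end{equation}

The passage from almost proper to proper colorings in the next lemma has a Euclidean counterpart in~\cite{KKV}.

\begin{lemma}\label{lem:gap}
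If $S$ has no measurable proper $k$-coloring, then there is $\gamma\in(0,1)$ such that
$\sum_{t=1}^k\ip{Af_t}{f_t}\geq2\gamma$ for all measurable $f_1,\ldots,f_k\geq0$ with sum $1$.
\end{lemma}
\begin{proof}
These tuples form a weakly compact set, on which the sum is weakly continuous because $A$ is compact. Suppose the sum vanishes for some tuple, which we may take to be Borel. Let $c(x)$ be the least $t$ with $f_t(x)>0$. Then for every edge $xy$ we have $c(gx)\neq c(gy)$ for almost all $g\in\mathrm{SO}(n)$.

Choose neighborhoods $B_j$ of the identity such that $\sigma\{x:c(gx)\neq c(x)\}\leq2^{-j}$ for $g\in B_j$. Take an ultrafilter on $\mathrm{SO}(n)$ containing every measurable set whose relative measure in $B_j$ tends to $1$. Let $c'(x)$ be the limit of $c(gx)$ along this ultrafilter. Then $c'$ is proper on every edge. It agrees with $c$ almost everywhere, so it is measurable, a contradiction.
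\end{proof}

Until the end of Section~\ref{sec:mirror} we assume that $a$ is algebraic, and we fix $k$ and $\gamma$ as in Lemma~\ref{lem:gap}. Let $\Qb\subset\C$ be the field of algebraic numbers. Let $S_0\subset S$ and $G\subset\mathrm O(n)$ consist of the points and matrices with algebraic entries. Put $\omega(x)=x_1+ix_2$. The group $T=\{u\in\Qb:|u|=1\}$ embeds in $G$: the point $ux$ is obtained from $x$ by multiplying $\omega(x)$ by $u$.

For a finitely supported function $\Delta$ on $S_0\times S_0$, put
\[
\ip\Delta\phi=\sum_{x,y}\Delta(x,y)\phi(x,y),\qquad
\|\Delta\|_*=\sum_x\Bigl(\sum_y\Delta(x,y)^2\Bigr)^{1/2}.
\]
We call $\Delta$ a \emph{$\delta$-test} if it is real and symmetric, $\sum|\Delta(x,y)|\leq2$, $\|\Delta\|_*\leq\delta$, and
\begin{equation}\label{eq:test}
\sum_{c(x)=c(y)}\Delta(x,y)\geq\gamma
\quad\text{for every proper $k$-coloring $c$ of $S_0$.}
\end{equation}
The set of $\delta$-tests is convex and $G$-invariant.

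We build tests by rotating nearly adjacent pairs into edges. Rotations about a fixed axis were used to produce many unit distances by Swanepoel and Valtr~\cite{SV}. Let $\mu_j$ be finitely supported probability measures on $S_0$ converging weakly to $\sigma$. Partition $S$ into finitely many cells of positive measure with null boundaries. For large $j,j'$ define a random pair $(x,y)$ as follows. Draw a random edge $(x_0,y_0)$. Then independently draw $x$ from $\mu_j$ conditioned on the cell of $x_0$, and $y$ from $\mu_{j'}$ conditioned on the cell of $y_0$.

Almost every edge has $\im(\overline{\omega(x_0)}\omega(y_0))\neq0$. Fix a compact set of such edges of probability at least $1-\gamma$, and let $\mathcal E$ be the event that $(x_0,y_0)$ belongs to it. If the cells are small, then on $\mathcal E$ the implicit function theorem gives a solution $u=u(x,y)$ of
\begin{equation}\label{eq:correct}
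a=\ip x{uy}=\tfrac12\Bigl(\overline{\omega(x)}\omega(y)u+\omega(x)\overline{\omega(y)}u^{-1}\Bigr)+\sum_{t\geq3}x_ty_t
\end{equation}
with $|u|=1$. This \emph{correction} $u$ is algebraic, and $|u-1|$ tends to zero uniformly with the diameter of the cells.

\begin{lemma}\label{lem:test}
Fix $\delta>0$ and a partition into small cells. For all large $j,j'$ there is a $\delta$-test $\Delta$ such that every symmetric $T$-invariant kernel $\phi$ satisfies
\[
\ip\Delta\phi=\E\,\one_{\mathcal E}\bigl(\phi(x,y)-\phi(x,uy)\bigr).
\]
\end{lemma}
\begin{proof}
Let $t$ be an independent uniform element of a finite set $\Phi\subset T$. Take the law of $(tx,ty)$ minus the law of $(tx,tuy)$, both restricted to $\mathcal E$, and let $\Delta$ be its symmetrization. For fixed $t$, apply Lemma~\ref{lem:gap} or rather its two-sided form as follows. We first arrange that both endpoints are drawn from the same measure: from now on, in the definition of $(x,y)$, both $\mu_j$ and $\mu_{j'}$ are replaced by an average
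\begin{equation}\label{eq:average}
\mu=\frac1L(\mu_{j_1}+\cdots+\mu_{j_L}),\qquad j\leq j_1<\cdots<j_L\leq j',
\end{equation}
where $L\geq1$ and the indices are arbitrary. The lemma is asserted, and will be used, only for the pair drawn from such a measure $\mu$. Lemma~\ref{lem:gap}, applied to the step functions giving the $\mu$-frequencies of the colors $c(tx)$ in each cell, shows that $c(tx)=c(ty)$ with probability at least $2\gamma$. The pair $(tx,tuy)$ is an edge, so \eqref{eq:test} follows.

Let $\beta$ be the largest mass of a $T$-orbit under $\mu$ conditioned on a cell. The orbits lie in a compact family of $\sigma$-null circles, so $\beta\to0$ as $j\to\infty$, uniformly in \eqref{eq:average}. Condition on $t$, the random edge and $x$. Then $tx$ is fixed, while $ty$ and $tuy$ have atoms of mass at most $\beta$. By the triangle inequality, the restricted laws of $(tx,ty)$ and $(tx,tuy)$ have norm $\|\cdot\|_*$ at most $\sqrt\beta$. The same holds for $(ty,tx)$ and $(ty,tu^{-1}x)$. Since $T$ is abelian, we can choose $\Phi$ almost invariant under the finitely many values of $u$. Then the law of $(tuy,tx)$ is arbitrarily close in $\ell^1$ to that of $(ty,tu^{-1}x)$, and $\|\Delta\|_*\leq3\sqrt\beta\leq\delta$.
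\end{proof}

We will use the condition $\|\Delta\|_*\leq\delta$ to show that random phases move the range of $\Delta$ away from itself. Regard $\Delta$ as a matrix indexed by a finite set $Y\subset S_0$. For $d\in\C^Y$ with $|d_x|=1$, put
\[
\Gamma(d)=\max\bigl\{\|\Delta s\|_1-\|d\cdot\Delta s-\Delta s'\|_1:\ s,s'\in\C^Y,\ \|s\|_\infty,\|s'\|_\infty\leq1\bigr\},
\]
where the product is coordinatewise. This function is continuous and takes values in $[0,2]$.

\begin{lemma}[Random phases]\label{lem:phases}
Let $\Delta$ be a $\delta$-test. Suppose that the $d_x$ have mean zero and are independent, except that $d_{-x}=d_x$ whenever $\pm x\in Y$. Then $\E\Gamma(d)\leq16\delta$.
\end{lemma}
\begin{proof}
Split $Y$ into two sets without antipodal pairs, and let $I$ be one of them. Write $\alpha=\Delta s$ and $\beta=\Delta s'$. We have $\E|d_x\alpha_x-\beta_x|=\E|\alpha_x-\bar d_x\beta_x|\geq|\alpha_x|$. Gaussian symmetrization and the Sudakov--Fernique inequality (see~\cite{Vershynin}) give
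\begin{align*}
\E\max_{s,s'}\sum_{x\in I}\bigl(|\alpha_x|-|d_x\alpha_x-\beta_x|\bigr)
&\leq\sqrt{2\pi}\,\E\max_{s,s'}\sum_{x\in I}g_x|d_x\alpha_x-\beta_x|\\
&\leq\sqrt{2\pi}\,\E\max_{s,s'}\re\sum_{x\in I}(g_x+ig'_x)(d_x\alpha_x-\beta_x),
\end{align*}
where $g_x,g_x'$ are independent standard Gaussians. The last expectation equals
\[
2\sum_y\E\Bigl|\sum_{x\in I}(g_x+ig_x')\Delta(x,y)\Bigr|\leq2\sqrt2\,\delta .
\]
Adding the two parts gives $\E\Gamma(d)\leq8\sqrt\pi\,\delta$.
\end{proof}

\section{Deep points and small corrections}\label{sec:deep}
A \emph{place} $w$ of $\Qb$ is an absolute value $|\cdot|_w$ extending the usual or an $\ell$-adic absolute value of $\Q$. Let $w_0$ be the usual absolute value of $\C$, and define $\bar w$ by $|y|_{\bar w}=|\bar y|_w$. Fix Galois number fields $K_1\subset K_2\subset\cdots$ with union $\Qb$. Let $\Omega_l$ be the set of places that lie above $\infty$ or above a prime $\ell\leq l$ and differ from $w_0$ on $K_l$. These sets increase with $l$ and are invariant under $w\mapsto\bar w$. Put
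\[
\|y\|_l=\max\bigl\{|y|_w:w\in\Omega_l\cup\{w_0\}\bigr\}.
\]
These norms make $\Qb^*$ a topological group. The notation $u\to1$ will refer to this topology.

We need a function $s:\bigcup_l\Omega_l\to\{\pm1\}$ with $s(\bar w)=-s(w)$ that, on each $\Omega_l$, depends only on the restriction of $w$ to some number field. By weak approximation, choose $y$ close to $1$ on $\Omega_l$ and close to $-1$ at $w_0$. Then $\vartheta=\sqrt{(y+\bar y)/2}$ satisfies $\bar\vartheta=-\vartheta$, and $|\vartheta^2-1|_w<1/4$ on $\Omega_l$. For $w\in\Omega_l\setminus\Omega_{l-1}$, where $\Omega_0=\varnothing$, let $s(w)$ be the unique sign with $|\vartheta-s(w)|_w<1/2$.

Call $x\in S_0$ \emph{$l$-deep} if $x_3\neq0$ and, for every $w\in\Omega_l$, the numbers
\[
1/x_3,\qquad x_2/x_3-is(w),\qquad x_t/x_3\quad(t\neq2,3)
\]
have $w$-absolute value at most $1/l$. Thus, at each place of $\Omega_l$, all $l$-deep points are near one point at infinity of the quadric $\sum x_t^2=1$. This imitates the half-plane coordinates used for the hyperbolic plane in~\cite{Hyp}.

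\begin{lemma}\label{lem:small}
For all $l$ and $\eps>0$ there is $l'$ with the following property. If $x,y$ are $l'$-deep, $u\in T$ and $\ip x{uy}=a$, then $|u-1|_w\leq\eps$ for all $w\in\Omega_l$.
\end{lemma}
\begin{proof}
As $l'\to\infty$ we have $\omega(x)/x_3\to-s(w)$ and $\overline{\omega(x)}/x_3\to s(w)$ uniformly on $\Omega_l$, and likewise for $y$. Multiplying \eqref{eq:correct} by $-2u/(x_3y_3)$ gives a quadratic equation for $u$ whose coefficients tend to those of $(u-1)^2$.
\end{proof}

For $z\in\Qb$ let $R_z\in G$ be the rotation that fixes $x_4,\ldots,x_n$ and satisfies
\begin{equation}\label{eq:rotation}
\omega(R_zx)=\frac{F_x(z)}{1+z\bar z},\qquad
(R_zx)_3=\frac{(1-z\bar z)x_3+\bar z\,\omega(x)+z\,\overline{\omega(x)}}{1+z\bar z},
\end{equation}
where $F_x(z)=\omega(x)-2x_3z-\overline{\omega(x)}z^2$. Note that $R_0$ is the identity.

\begin{lemma}\label{lem:deep}
Let $Y\subset S_0$ be a finite set of points with $x_3\neq0$, and let $l\geq1$. There are $z_0\in\Qb$ and $\eps>0$ such that $\|z-z_0\|_l\leq\eps$ implies that $|z|\leq1/l$, that $F_x(z)\neq0$, and that $R_zx$ is $l$-deep, for all $x\in Y$.
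\end{lemma}
\begin{proof}
By weak approximation, $z$ can be arbitrarily close to $0$ at $w_0$ and to $s=s(w)$ at every $w\in\Omega_l$. At such a place $\bar z$ is close to $-s$, so $1+z\bar z$ is close to $0$. The numerators of $\omega(R_zx)$, $\overline{\omega(R_zx)}$ and $(R_zx)_3$ are close to $-sb$, $sb$ and $b$, where $b=2(x_3-isx_2)\neq0$. All three conclusions follow once the approximation is close enough.
\end{proof}

\section{Randomizing discontinuous characters}\label{sec:random}
A \emph{character} is a homomorphism to the unit circle. Let $(X,M)$ be a probability space, and let $\psi_\xi$, $\xi\in X$, be characters of $\Qb^*$ such that each function $\psi(u):\xi\mapsto\psi_\xi(u)$ is measurable. Every random algebraic number below takes finitely many values.

\begin{lemma}\label{lem:split}
There is a measurable set $Z\subset X$ with the following properties.
\begin{enumerate}
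\item[(a)] On $Z$ we have $\psi(u)\to1$ in measure as $u\to1$.
\item[(b)] For all $l$ and $\eps>0$ there is a random $u$ with $\|u-1\|_l\leq\eps$ and $\int_{X\setminus Z}|\E\psi(u)|\,dM\leq\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal C\subset L^2(M)$ be the intersection, over all neighborhoods $U$ of $1$, of the closed convex hulls of $\{\psi(u):u\in U\}$. It contains $1$, is closed under multiplication, and consists of functions bounded by $1$. Its unique element $e$ of least norm therefore satisfies $e\varphi=e$ for all $\varphi\in\mathcal C$. Hence $e=\one_Z$ for some $Z$, which gives (b), and every $\varphi\in\mathcal C$ equals $1$ on $Z$. All weak cluster points of $\psi(u)$ as $u\to1$ lie in $\mathcal C$. So $\int_Z|1-\psi(u)|^2=2\int_Z(1-\re\psi(u))\to0$.
\end{proof}

By (b), $Z$ is the largest set satisfying (a), up to null sets. For $m\in\Z$ let $Z_m$ be the corresponding set for the characters $\psi_\xi^m$. The aim of this section is the following statement.

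\begin{proposition}\label{prop:random}
Let $p_1,\ldots,p_V,z_0\in\Qb$ be distinct, let $l,m_0\geq1$, and let $\eps>0$. There is a random $z\in\Qb\setminus\{p_1,\ldots,p_V\}$ with $\|z-z_0\|_l\leq\eps$ such that
\[
\int_{X\setminus Z_{m_v}}\Bigl|\E\prod_{j=1}^V\psi(z-p_j)^{m_j}\Bigr|\,dM\leq\eps
\]
for all integers $m_1,\ldots,m_V\in[-m_0,m_0]$ and all $v\leq V$.
\end{proposition}

We first reduce such averages to integrals over local fields. Averages of this kind over $\Z$ were studied by Frantzikinakis and Host~\cite{FH}. Let $K$ be a number field of degree $D$ containing $i,p_1,\ldots,p_V$. Write $\mathcal O$ for its ring of integers, $\A$ for its adele ring, and $K_w$ for its completions. For finite $w$, let $\mathcal O_w$ be the valuation ring and $q_w$ the size of the residue field. We use two known results.

\begin{enumerate}
\item[(E)] The action of $K^*$ on $\A$ by multiplication is ergodic for the additive Haar measure~\cite{LN}.
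\item[(S)] Identify $\mathcal O$ with $\Z^D$ by an integral basis. Given integers $s\geq2$, $C\geq1$ and a real $\eps>0$, there are $Q,R$ such that the following holds for large $N$, with $\widetilde N$ the least prime above $CN$. Restrict a multiplicative function of modulus at most $1$ to $\{1,\ldots,N\}^D$ and extend it by zero to $(\Z/\widetilde N\Z)^D$. The result is the sum of a function of Gowers norm $\|\cdot\|_{U^s}\leq\eps$ and a function of modulus at most $1$ that changes by at most $R/N$ when $Q$ is added to a coordinate~\cite[Theorem~1.10]{Sun}.
\end{enumerate}
Changing the signs of the basis vectors and summing, we get (S) for the box $[-N,N]^D$, with the second summand bounded by $2^D$.

Call a character $\psi$ of $K^*$ \emph{adelic} if some nonzero $\kappa\in L^\infty(\A)$ satisfies $\kappa(uy)=\psi(u)\kappa(y)$ for all $u\in K^*$. By (E), $|\kappa|$ is constant and $\kappa$ is unique up to a scalar. Hence $\kappa(ty)=\Psi(t)\kappa(y)$ for every idele $t$. Here $\Psi$ is a character, and it is continuous because the ideles act continuously on $L^1(\A)$. Let $\psi_w$ be its local components. Almost all of them are unramified, and
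\begin{equation}\label{eq:product}
\psi(u)=\prod_w\psi_w(u)\qquad(u\in K^*).
\end{equation}
For any finite set $\Sigma$ of places, $\kappa(y)$ is the product of $\prod_{w\in\Sigma}\psi_w(y_w)$ and a function of the other coordinates. Given adelic $\psi_1,\ldots,\psi_V$, put $H_w(z)=\prod_v\psi_{v,w}(z-p_v)$.

\begin{lemma}[From global to local averages]\label{lem:global}
Let $\Sigma$ be a finite set of places of $K$ containing the archimedean ones. Let $\nu$ be a probability measure on $K_\Sigma=\prod_{w\in\Sigma}K_w$ with a continuous compactly supported density. There are random $z_N\in K\setminus\{p_1,\ldots,p_V\}$ in the support of $\nu$ with the following property. For any characters $\psi_1,\ldots,\psi_V$ of $K^*$, the number
\[
\Theta=\limsup_{N\to\infty}\Bigl|\E\prod_v\psi_v(z_N-p_v)\Bigr|
\]
is zero unless all $\psi_v$ are adelic. If they are, then
\[
\Theta\leq\Bigl|\int\prod_{w\in\Sigma}H_w(z_w)\,d\nu\Bigr|
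\qquad\text{and}\qquad
\Theta\leq\frac1{q_w}+\Bigl|\int_{\mathcal O_w}H_w\Bigr|\quad(w\notin\Sigma),
\]
where $\mathcal O_w$ has measure one.
\end{lemma}
\begin{proof}
Define a probability density $\Phi$ on $\A^2$ as follows. The component at $\Sigma$ is $(zt,t)$, where $z$ has law $\nu$ and $t$ is independent, with a continuous density compactly supported in $K_\Sigma^*$. The other components are independent and uniform on $\mathcal O_w^2$. Let $y^{(N)}$ denote the adele obtained from $y$ by dividing its archimedean components by $N$. Normalize Haar measure so that $N^{-D}\sum_{y\in K}\varphi(y^{(N)})\to\int\varphi$ for $\varphi\in C_c(\A)$.

Put $L_0(y)=y_2$ and $L_v(y)=y_1-p_vy_2$. Choose $y\in K^2$ with all $L_v(y)\neq0$, with probability proportional to $\Phi(y^{(N)})$, and let $z_N=y_1/y_2$. The excluded pairs have negligible weight. Put $\psi_0=\overline{\psi_1\cdots\psi_V}$ and $\psi_v(0)=0$. Pass to a subsequence that attains the upper limit and along which each measure $N^{-D}\sum_{y\in K}\psi_v(y)\delta_{y^{(N)}}$ converges vaguely. The limit has a density $\kappa_v$ with $|\kappa_v|\leq1$ and $\kappa_v(uy)=\psi_v(u)\kappa_v(y)$ for $u\in K^*$. We claim that
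\begin{equation}\label{eq:limit}
N^{-2D}\sum_{y\in K^2}\Phi(y^{(N)})\prod_{v=0}^V\psi_v(L_v(y))\longrightarrow\int_{\A^2}\Phi\prod_{v=0}^V\kappa_v\circ L_v .
\end{equation}

Let $\rho\in C_c(\A)$ be a probability density supported near $0$, and put
\[
\psi_v^\rho(y)=N^{-D}\sum_{h\in K}\rho(h^{(N)})\psi_v(y-h).
\]
Then $\psi_v^\rho(y)-(\kappa_v*\rho)(y^{(N)})\to0$ uniformly while $y^{(N)}$ stays in a compact set. So \eqref{eq:limit} holds with $\psi_v^\rho$ and $\kappa_v*\rho$ in place of $\psi_v$ and $\kappa_v$. As the support of $\rho$ shrinks, $\kappa_v*\rho\to\kappa_v$ locally in $L^1$, which handles the right side.

On the left side, after multiplication by a fixed integer, all arguments lie in a box of side $O(N)$ in $\mathcal O$. Apply (S) to a slightly larger box, with $s=V+1$ and with $C$ large enough to avoid wraparound. Averaging by $\rho$ does not increase the Gowers norm of the first summand, up to a factor $1+o(1)$. It changes the second summand arbitrarily little when the support of $\rho$ is small, since the shifts are then divisible by $Q$ and short compared with $N$. Hence $\psi_v-\psi_v^\rho$ agrees on the relevant box with a bounded function of arbitrarily small $U^{V+1}$ norm.

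For large $N$, any two of the forms $L_v$ are coordinates on $(\mathcal O/\widetilde N\mathcal O)^2$. Repeated use of the Cauchy--Schwarz inequality therefore gives the generalized von Neumann inequality
\[
\Bigl|\E\prod_{v=0}^Vf_v\circ L_v\Bigr|\leq\min_v\|f_v\|_{U^{V+1}}\qquad(|f_v|\leq1)
\]
on this group. Up to an arbitrarily small uniform error, the weight $\Phi(y^{(N)})$ is a finite sum of smooth cutoffs times indicators of residue classes. Such a sum has bounded Fourier $\ell^1$ norm, and each additive character can be absorbed into $f_0$ and $f_1$ without changing their Gowers norms. So we may replace $\psi_v$ by $\psi_v^\rho$, one factor at a time, with an arbitrarily small error. This proves \eqref{eq:limit}.

If some $\psi_v$ is not adelic, then $\kappa_v=0$. Otherwise the integral in \eqref{eq:limit} factors into an integral over $\Sigma$, an integral at any given $w\notin\Sigma$, and a remaining factor. Each has modulus at most $1$. At $\Sigma$ the variables $z$ and $t$ separate, which gives the first bound. At $w$, the coordinate $y_2$ is a nonunit with probability $1/q_w$. Otherwise $y_1/y_2$ is uniform on $\mathcal O_w$ and independent of $y_2$, which gives the second bound.
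\end{proof}

The field $K$ will be chosen last, so the local estimates must not depend on it. In the next two lemmas $p_1,\ldots,p_V,z_0$ are fixed and $K$ is any number field containing them and $i$.

\begin{lemma}\label{lem:finite}
Let $w$ be a place of $K$ above a prime $\ell$, and let $\psi_{1,w},\ldots,\psi_{V,w}$ be continuous characters of $K_w^*$.
\begin{enumerate}
\item[(a)] If the $p_v$ are integral and pairwise incongruent at $w$, and some $\psi_{v,w}$ is ramified, then $|\int_{\mathcal O_w}H_w|\leq3V/\sqrt{q_w}$.
\item[(b)] Let $\rho$ be a power of $1/\ell$ that is less than all $|z_0-p_v|$ at all places above $\ell$. For every $\eps>0$ there is $\tau\in(0,1)$, independent of $K$ and $w$, such that the mean of $H_w$ over $\{|z-z_0|_w\leq\rho\}$ has modulus at most $\eps$ whenever some $\psi_{v,w}$ is nontrivial on $\{|y-1|_w\leq\tau\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
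(a) Discard the $V$ residue classes of the $p_v$. Let $e$ be the largest conductor exponent. If $e=1$, the claim follows from Weil's bound for multiplicative character sums. If $e\geq2$, write $\psi_{v,w}(1+\pi^{e-1}h)=\mathbf e(\beta_vh)$, where $\pi$ is a uniformizer and $\mathbf e$ is a nontrivial additive character of the residue field. Not all $\beta_v$ vanish. Averaging over the shifts $z\mapsto z+\pi^{e-1}h$ cancels every residue class with $\sum_v\beta_v/(z-p_v)\neq0$. Fewer than $V$ classes remain.

(b) Let $t\leq\tau$ be least such that some $\psi_{v,w}$ is nontrivial on $\{|y-1|_w\leq t\}$. Take an additive character $\mathbf e$ of $K_w$ that is trivial on $\{|h|_w<t\}$ but not on $\{|h|_w\leq t\}$. On the ideal $I=\{|h|_w^2<t\}$ the map $h\mapsto\psi_{v,w}(1+h)$ is an additive character, so it equals $\mathbf e(\beta_vh)$. By the choice of $t$ we have $\max_v|\beta_v|_w=1$. Put $B(z)=\sum_v\beta_v/(z-p_v)$ and write $\rho=\ell^{-m}$. On the disc,
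\[
H_w(z+h)=H_w(z)\,\mathbf e(hB(z))\qquad(h\in\ell^mI).
\]
Averaging over $h$ leaves only points with $|B(z)|_w\leq\ell\sqrt\tau/\rho$.

The polynomial $B(z)\prod_v(z-p_v)$ has degree less than $V$, and its absolute value at one of the $p_v$ is bounded below by a constant. Fix a power $\rho'\leq\eps\rho/V$ of $1/\ell$. For small $\tau$, Lagrange interpolation shows that there are no $V$ remaining points at mutual distances greater than $\rho'$. So the remaining points lie in fewer than $V$ discs of radius $\rho'$. Each has relative measure at most $\rho'/\rho$.
\end{proof}

At the archimedean places the estimate must also be independent of their number. Represent each such place $w$ by an embedding of $K$ in $\C$, and identify $z_0$ and the $p_v$ with their images. Fix $\rho>0$ so that the closed disc of radius $\rho$ about $z_0$ avoids the $p_v$ in every embedding. Choose branches of the logarithms and put $\Lambda_w(z)=(\log(z-p_v))_v\in\C^V$. We use the real inner product on $\C^V$. For a density $\varphi$ on the disc, write $\widehat\varphi(\beta)=\int e^{i\ip\beta{\Lambda_w}}\varphi$.

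\begin{lemma}\label{lem:arch}
For every $\eps>0$ there is $\tau'>0$, independent of $K$, with the following property. There are smooth probability densities $\varphi_{w,\eta}$ supported in these discs, depending affinely on $\eta\in\C^V$ with $|\eta|\leq\tau'$, such that
\[
\Bigl|\prod_w\widehat\varphi_{w,\eta_w}(\beta_w)-\prod_we^{i\ip{\beta_w}{\eta_w}}\widehat\varphi_{w,0}(\beta_w)\Bigr|\leq\eps
\]
for all $|\eta_w|\leq\tau'$ and all $\beta_w$. The products may run over any set of archimedean places.
\end{lemma}
\begin{proof}
Only finitely many maps $\Lambda=\Lambda_w$ occur, so the constants below are uniform. Fix a smooth density $\varphi_0$ supported inside the disc. Subtracting a constant from $\Lambda$, we may assume that its mean is zero. The functions $1/(z-p_v)$ are linearly independent, so the analytic surface $\Lambda$ lies in no real affine hyperplane. Thus its covariance matrix $\Xi$ is invertible, and $\widehat\varphi_0(\beta)\to0$ as $|\beta|\to\infty$~\cite[Chapter~VIII, \S3.2]{Stein}. Put
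\[
\varphi_\eta=(1+\ip{\Xi^{-1}\eta}\Lambda)\varphi_0 .
\]
For small $\eta$ this is a probability density, it is at least $\varphi_0/2$, and it gives $\Lambda$ the mean $\eta$.

Put $m(\beta)=\min(1,|\beta|^2)$. For some $c>0$ we have $|\widehat\varphi_\eta(\beta)|\leq e^{-cm(\beta)}$. This holds for $\eta=0$ by the preceding facts, and then for small $\eta$, with a smaller $c$, because $\varphi_\eta\geq\varphi_0/2$. Moreover, uniformly in $\beta$,
\[
|\widehat\varphi_\eta(\beta)-e^{i\ip\beta\eta}\widehat\varphi_0(\beta)|\leq o(1)\,m(\beta)\qquad(\eta\to0).
\]
Indeed, the difference vanishes for $\eta=0$, and vanishes with its gradient at $\beta=0$. So it is $O(|\eta||\beta|^2)$ for $|\beta|\leq1$. For $|\beta|\geq1$ it is at most $O(|\eta|)+|\widehat\varphi_0(\beta)|\min(2,|\beta||\eta|)$. Now replace the factors one at a time. With $b=\sum_wm(\beta_w)$, the total error is at most $o(1)\,be^{-c(b-1)}$, which is $o(1)$ uniformly in $b$.
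\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:random}]
It suffices to obtain the bound $6\eps$ for $\eps<1$. Choose $P\geq l$ such that $4V/\sqrt P\leq\eps$ and the $p_v$ are integral and pairwise incongruent at all places above primes greater than $P$. Call these places \emph{large}, and the others \emph{small}. At each small place fix a disc about $z_0$ of radius at most $\eps$, as in Lemmas~\ref{lem:finite}(b) and~\ref{lem:arch}. Choose $J$ with
\[
36/J\leq\eps,\qquad(1-\eps/20)^{J/12}\leq\eps,
\]
and put $B=VJ$. Choose $\tau<1/2$ suitable for Lemma~\ref{lem:finite}(b) at all primes $\ell\leq P$ and such that $8B^2\tau/\eps\leq\tau'$.

\medskip\noindent\textit{Disjoint blocks of places.}
The \emph{support} of $u\in\Qb^*$ consists of the small places with $|u-1|_w>\tau$ and the large places with $|u|_w\neq1$. If $\|u-1\|_{l'}\leq\tau$, then the support misses $\Omega_{l'}\cup\{w_0\}$ and is contained in $\Omega_{l''}$ for some $l''$. We can therefore choose, one after another, independent random numbers $u_b$, indexed by the $B$ pairs $b=(v,t)$ with $v\leq V$ and $t\leq J$, that have two properties. First, if $\Sigma_b$ is the union of the supports of the values of $u_b$, then the sets $\Sigma_b$ are pairwise disjoint and miss $\Omega_l\cup\{w_0\}$. Second,
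\begin{equation}\label{eq:wild}
\int_{X\setminus Z_m}|\E\psi(u_b)^m|\,dM\leq\frac\eps{4B}\qquad(|m|\leq m_0).
\end{equation}
For this, let $u_b$ be a product of independent numbers supplied by Lemma~\ref{lem:split}(b), one for each $m$.

Let $K$ contain $i$, $z_0$, the $p_v$ and all values of the $u_b$. Regard each $\Sigma_b$ as a finite set of places of $K$. Let $\Sigma_0$ consist of the remaining small places, and let $\Sigma$ be the union of all these blocks.

\medskip\noindent\textit{A measure on $K_\Sigma$.}
Draw the numbers $u_b$, and then draw the coordinates in different blocks independently. The block $\Sigma_0$ is always \emph{free}. Every other block is \emph{pinned} with probability $\eps$, and is free otherwise.

In a free block $\Sigma_{b'}$, the finite coordinates are independent and uniform, on the chosen disc for small $w$ and on $\mathcal O_w$ for large $w$. For the archimedean coordinates draw independent $s_b$, $b\neq b'$, uniformly from $[-4B/\eps,4B/\eps]$. Then use the product of the densities $\varphi_{w,\eta_w}$, where the $v$th coordinate of $\eta_w$ is
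\[
\sum_{b=(v,t)\neq b'}s_b\log u_b .
\]
The logarithms are taken at $w$, where $|u_b-1|_w\leq\tau$. Hence $|\eta_w|\leq\tau'$.

In a pinned block $\Sigma_b$ with $b=(v,t)$, draw one uniform $e\in\{0,1\}$ and put
\[
z_w=p_v+\pi_w^h\,u_b^e\,y_w\qquad(w\in\Sigma_b).
\]
Here $0<|\pi_w|_w<1$, the $y_w$ are independent with continuous compactly supported densities, and $h$ is a large integer.

Apply Lemma~\ref{lem:global} to the resulting measure $\nu_h$. The numbers $z_N$ satisfy $\|z_N-z_0\|_l\leq\eps$, because all places in $\Omega_l\cup\{w_0\}$ restrict to $\Sigma_0$.

\medskip\noindent\textit{The estimate.}
Fix $m_1,\ldots,m_V$ and $v$. Let $\xi\notin Z_{m_v}$ and put $\psi_j=\psi_\xi^{m_j}$. By \eqref{eq:wild}, outside a set of $\xi$ of measure at most $\eps$ we have $|\E\psi_v(u_b)|\leq1/4$ for every $b$. We show that for such $\xi$
\begin{equation}\label{eq:four}
\limsup_{h\to\infty}\ \limsup_{N\to\infty}\Bigl|\E\prod_j\psi_j(z_N-p_j)\Bigr|\leq4\eps .
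\end{equation}
Two applications of Fatou's lemma then finish the proof, on taking $h$ and then $N$ large.

By Lemmas~\ref{lem:global} and~\ref{lem:finite}(a), we may assume that all $\psi_j$ are adelic on $K$ and unramified outside $\Sigma$. Call $b=(v,t)$ \emph{active} if $\re\psi_v(u_b)\leq1/2$. Each such $b$ is active with probability at least $1/6$. By Chebyshev's inequality, with probability at least $1-\eps$ there are at least $J/12$ active indices. Condition on such values of the $u_b$. The expectation of $\prod_{w\in\Sigma}H_w(z_w)$ is now a product of factors $I_{b'}$, one for each block, with $|I_{b'}|\leq1$. It suffices to bound the modulus of this product by $3\eps+o(1)$ as $h\to\infty$.

Suppose that, at a finite place $w\in\Sigma_{b'}$, the character $\psi_{v,w}$ is ramified and $w$ is large, or it is nontrivial on $\{|y-1|_w\leq\tau\}$ and $w$ is small. Then $|I_{b'}|\leq2\eps$ by Lemma~\ref{lem:finite}. So we may assume that $\psi_{v,w}(u_b)=1$ for all $b$ and all finite $w\notin\Sigma_b$.

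At archimedean places write $\psi_{j,w}(e^y)=e^{i\ip{\beta_{j,w}}y}$. For $b=(v,t)$ and $b'\neq b$ put
\[
\theta_{bb'}=\sum_{w\in\Sigma_{b'},\ w\mid\infty}\ip{\beta_{v,w}}{\log u_b}.
\]
If $|\theta_{bb'}|\geq1/(4B)$, then $|\E e^{is_b\theta_{bb'}}|\leq\eps$, and Lemma~\ref{lem:arch} gives $|I_{b'}|\leq3\eps$. So we may assume that all $|\theta_{bb'}|<1/(4B)$.

By \eqref{eq:product}, the arguments of $\psi_v(u_b)$ and $\zeta_b=\prod_{w\in\Sigma_b}\psi_{v,w}(u_b)$ now differ by at most $1/4$. For active $b$ this gives $|\arg\zeta_b|\geq\pi/3-1/4>\pi/4$. When $\Sigma_b$ is pinned, the factors $\psi_{j,w}(z_w-p_j)$ with $j\neq v$ tend uniformly to constants as $h\to\infty$. Averaging over $e$ gives
\[
\limsup_{h\to\infty}|I_b|\leq1-\eps+\eps\,\frac{|1+\zeta_b|}2\leq1-\frac\eps{20}.
\]
The product over the active indices is at most $\eps+o(1)$ by the choice of $J$. This proves \eqref{eq:four}.
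\end{proof}

\section{Excluding an extremal kernel via a reflection}\label{sec:mirror}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $S_0$ has a proper $k$-coloring while $S$ has no measurable one. With $\gamma$ from Lemma~\ref{lem:gap} and $C_\eta$ from \eqref{eq:compact}, put
\[
\eta=\frac\gamma{12},\qquad\gamma_1=\frac\gamma{16C_\eta},\qquad\delta=\Bigl(\frac{\gamma\gamma_1}{32}\Bigr)^2 .
\]

\medskip\noindent\textit{An extremal kernel.}
Let $\mathcal P$ be the set of real positive semidefinite kernels on $S_0$ with diagonal at most $1$. It is convex, and compact under pointwise convergence. Put
\[
\lambda=\inf_\Delta\max_{\phi\in\mathcal P}\ip\Delta\phi,
\]
where $\Delta$ runs over the $\delta$-tests, which exist by Lemma~\ref{lem:test}. The kernel $\one_{c(x)=c(y)}$ of a proper coloring lies in $\mathcal P$, so $\gamma\leq\lambda\leq2$. By the minimax theorem, some $\phi\in\mathcal P$ satisfies
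\begin{equation}\label{eq:extremal}
\ip\Delta\phi\geq\lambda\qquad\text{for every $\delta$-test $\Delta$.}
\end{equation}
These kernels form a compact convex $G$-invariant set. By the Markov--Kakutani theorem we may take $\phi$ to be $T$-invariant.

Represent $\phi$ as a Gram matrix and apply the spectral theorem to the resulting action of the countable abelian group $T$. We obtain a probability space $(X,M)$, characters $\theta_\xi$ of $T$, and functions $f_x\in L^2(M)$ with
\[
\phi(x,y)=\ip{f_x}{f_y},\qquad\|f_x\|_2\leq1,\qquad f_{ux}(\xi)=\theta_\xi(u)f_x(\xi).
\]
Define characters of $\Qb^*$ by $\psi_\xi(y)=\theta_\xi(y/\bar y)$. Let $Z_m$ be as in Section~\ref{sec:random}, and put $W=X\setminus Z_1$.

\medskip\noindent\textit{A nearly optimal test.}
Fix a $\delta$-test $\Delta$, indexed by a finite set $Y$, whose maximum on $\mathcal P$ is at most $\lambda+\delta$. Semidefinite duality gives weights $\pi_x\geq0$ with
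\[
\diag(\pi)-\Delta\succeq0,\qquad\gamma\leq\sum_x\pi_x\leq\lambda+\delta\leq3 .
\]
Let $g\in G$. Apply \eqref{eq:extremal} to the image of $\Delta$ under $g$. It shows that the quadratic form $\diag(\pi)-\Delta$ is at most $\delta$ on the family $(f_{gx})_{x\in Y}$. This form is at most $5$ on every family of unit vectors. The Cauchy--Schwarz inequality for the form gives
\begin{equation}\label{eq:critical}
\sum_x\Bigl\|\pi_xf_{gx}-\sum_y\Delta(x,y)f_{gy}\Bigr\|_2\leq3\sqrt\delta\qquad(g\in G).
\end{equation}

\medskip\noindent\textit{Placing the test.}
Call $g^0\in\mathrm{SO}(n)$ generic if $\omega(g^0x)\neq0$ and $(g^0x)_3\neq0$ for $x\in Y$, and the projections of $g^0x$ and $g^0y$ to the first three coordinates are not proportional for $x\neq\pm y$ in $Y$. Generic rotations form an open dense set, and algebraic rotations are dense. Choose random generic $g_j^0\in G$, each with finitely many values, whose laws converge to Haar measure on $\mathrm{SO}(n)$.

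Let $Y'\subset Y$ contain one point from each set $Y\cap\{x,-x\}$, $x\in Y$. For generic $g^0$, each polynomial $F_{g^0x}$ is quadratic with nonzero discriminant. Two of them with distinct $x\in Y'$ have no common root $z$, since otherwise $R_z$ would send both projections to the third axis. For each value $g^0$ of $g_j^0$, apply Lemma~\ref{lem:deep} to $g^0Y$ with $l=j$. Then apply Proposition~\ref{prop:random} to these $2|Y'|$ roots, with $l=m_0=j$ and with $\eps$ decreased to at most $1/j$. Put $g_j=R_zg_j^0$.

Let $\mu_j$ be the law of $g_jx$, where $x\in Y$ is drawn independently with probability proportional to $\pi_x$. Then $\mu_j$ is supported on $j$-deep points and converges weakly to $\sigma$. Passing to a subsequence, we may assume that the weak limits
\[
h=\lim_j\int|f_x|\,d\mu_j(x),\qquad h_R=\lim_j\int|f_x|\one_{|f_x|>R}\,d\mu_j(x)\quad(R=1,2,\ldots)
\]
exist in $L^2(M)$. They are nonnegative and have norm at most $1$. Since $\|h_R\|_1\leq1/R$, we have $\ip{h_R}h\to0$ as $R\to\infty$.

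\medskip\noindent\textit{The discontinuous characters carry mass.}
We claim that
\begin{equation}\label{eq:mass}
\int_Wh^2\,dM\geq\gamma_1 .
\end{equation}
Fix $R$ and a partition into small cells. Let $\mu$ be an average \eqref{eq:average} with $j$ large, and let $(x,y)$ and $u$ be the pair and the correction drawn from $\mu$. Every cell has $\mu$-measure at least half its $\sigma$-measure. Let $\alpha_x,\beta_y\geq0$ be functions of norm at most $1$ in $L^2(M)$. Average them over each cell, apply \eqref{eq:compact} for each $\xi$, and integrate over $\xi$. This gives
\begin{equation}\label{eq:cells}
\E\ip{\alpha_x}{\beta_y}\leq\eta+4C_\eta\Bigl\langle\int\alpha_x\,d\mu(x),\int\beta_y\,d\mu(y)\Bigr\rangle .
\end{equation}
By Lemma~\ref{lem:test} and \eqref{eq:extremal},
\[
\gamma\leq\E\,\one_{\mathcal E}\int|1-\theta_\xi(u)|\,|f_x|\,|f_y|\,dM .
\]
The integrand is at most
\[
R^2\one_{Z_1}|1-\theta_\xi(u)|+2|f_x||f_y|\bigl(\one_W+\one_{|f_x|>R}+\one_{|f_y|>R}\bigr).
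\]
We have $\theta_\xi(u)=\psi_\xi((1+u)/2)$. By Lemma~\ref{lem:small}, the correction $u$ lies in any prescribed neighborhood of $1$ once the cells are small and $j$ is large. Lemma~\ref{lem:split}(a) then bounds the contribution of the first term by $1/R$. Apply \eqref{eq:cells} to the other three terms. By the Banach--Saks theorem we can choose the indices in \eqref{eq:average} so that the $\mu$-averages of $|f_x|$ and $|f_x|\one_{|f_x|>R}$ are arbitrarily close in norm to $h$ and $h_R$. Hence
\[
\gamma\leq\frac1R+6\eta+8C_\eta\Bigl(\int_Wh^2\,dM+2\ip{h_R}h\Bigr).
\]
Letting $R\to\infty$ proves \eqref{eq:mass}.

\medskip\noindent\textit{The phases behave randomly.}
Put $d_j(\xi)=\bigl(\overline{\psi_\xi(\omega(g_jx))}\bigr)_{x\in Y}$. We claim that
\begin{equation}\label{eq:gamma}
\limsup_{j\to\infty}\int_Wh^2\,\E\Gamma(d_j)\,dM\leq16\delta .
\end{equation}
The characters $\psi_\xi$ are trivial on real numbers. So antipodal points have equal coordinates in $d_j$, and we regard $\Gamma$ as a function on the torus indexed by $Y'$. By \eqref{eq:rotation}, for a fixed value of $g_j^0$, the coordinate at $x$ is the conjugate of $\psi_\xi(z-p)\psi_\xi(z-p')$ times a unimodular factor independent of $z$. Here $p,p'$ are the roots belonging to $x$.

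By maximality, $Z_m\cap Z_{m'}\subset Z_{m-m'}$ up to a null set. Thus $\{m:\xi\in Z_m\}$ is a proper subgroup of $\Z$ for almost every $\xi\in W$. Its annihilator $H_\xi$ is a nontrivial closed subgroup of the circle, so its Haar measure has mean zero.

Approximate $\Gamma$ within $\eps$ by a trigonometric polynomial. Averaging this polynomial over $H_\xi^{Y'}$ deletes exactly the monomials that have an exponent $m$ with $\xi\notin Z_m$. By Lemma~\ref{lem:phases}, what remains has modulus at most $16\delta+\eps$ everywhere. By Proposition~\ref{prop:random}, the expectation of the deleted part at $d_j(\xi)$ tends to zero in measure on $W$. It is also bounded, and $\|h\|_2\leq1$. Letting $\eps\to0$ gives \eqref{eq:gamma}.

\medskip\noindent\textit{The mirror image.}
Let $\iota\in G$ change the sign of $x_2$. If $\omega(x)\neq0$, then $\iota x=ux$ with $u=\overline{\omega(x)}/\omega(x)$. So the vectors $v=(f_{g_jx}(\xi))_{x\in Y}$ and $v'=(f_{\iota g_jx}(\xi))_{x\in Y}$ satisfy $v'=d_j\cdot v$. Applying \eqref{eq:critical} to $g_j$ and to $\iota g_j$ gives
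\begin{equation}\label{eq:two}
\int h\,\|\pi\cdot v-\Delta v\|_1\,dM\leq3\sqrt\delta,\qquad
\int h\,\|d_j\cdot\Delta v-\Delta v'\|_1\,dM\leq6\sqrt\delta .
\end{equation}
Put $e_x=\sum_y|\Delta(x,y)|$, so that $\sum_xe_x\leq2$. For $t>0$, replacing the entries of $v$ of modulus greater than $t$ by zero changes $\Delta v$ by at most $t^{-1}\sum_xe_x|v_x|^2$ in $\ell^1$. The same holds for $v'$. The definition of $\Gamma$ gives
\[
\|\Delta v\|_1\leq\|d_j\cdot\Delta v-\Delta v'\|_1+t\,\Gamma(d_j)+\frac3t\sum_xe_x|v_x|^2 .
\]
Take $t=h(\xi)/\sqrt\delta$ where $h>0$, multiply by $h$, integrate over $W$, and take the expectation over $g_j$. By \eqref{eq:gamma} and \eqref{eq:two},
\[
\Bigl(\sum_x\pi_x\Bigr)\int_Wh^2\,dM
=\lim_j\E\int_Wh\,\|\pi\cdot v\|_1\,dM
\leq(3+6+16+6)\sqrt\delta<\gamma\gamma_1 .
\]
This contradicts \eqref{eq:mass}, since $\sum_x\pi_x\geq\gamma$. Hence $\chi_m\leq\chi$. The opposite inequality is trivial.
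\end{proof}

\section{Changing the radius}\label{sec:radius}
Let $A_\theta$ be the operator $A$ for $a=\cos\theta$. Its eigenvalue $P_j(\cos\theta)$ is a trigonometric polynomial of degree $j$ bounded by $1$, so it is $j$-Lipschitz in $\theta$ by Bernstein's inequality. It is also $O((j\sin\theta)^{-1/2})$, see~\cite[\S7.33]{Szego}. Therefore
\begin{equation}\label{eq:norm}
\|A_\theta-A_{\theta'}\|\to0\qquad\text{as}\quad|\theta-\theta'|/\sin\theta\to0 .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:large}]
By the de Bruijn--Erd\H{o}s theorem~\cite{dBE}, some finite unit-distance graph $H$ in $\R^{n-1}$ has $\chi(H)=\chi(\R^{n-1})$. Project $H$ radially to $S^{n-1}(r)$ from a tangent hyperplane. Let $\theta$ be the angle of a unit chord. As $r\to\infty$, each edge of $H$ subtends an angle $\theta'=(1+o(1))\theta$. Take any measurable proper coloring of the sphere and rotate the image of $H$ at random. A given edge is monochromatic with probability at most $\|A_{\theta'}-A_\theta\|$. By \eqref{eq:norm}, for large $r$ some rotation has no monochromatic edge. Thus $\chi_m(S^{n-1}(r))\geq\chi(H)$, and Theorem~\ref{thm:main} applies. The last assertion uses $\chi(\R^2)\geq6$~\cite{OpenAI}.
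\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:five}]
Define $\alpha\in(0,\pi)$ by $\cos\alpha=(2r^2-1)/(4r^2-1)$. Malen~\cite[Theorem~1.1]{Malen} proved that $\chi_m(S^2(r))\geq5$ for $r>1/\sqrt3$ if $\alpha/\pi$ is irrational or has an even numerator in lowest terms. In our case $\cos\alpha$ is a nonzero rational number in $(-1,1/2)$. So either $\alpha/\pi$ is irrational or $\alpha=2\pi/3$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
Lemma~\ref{lem:gap} holds for every radius. With \eqref{eq:norm} it shows that $\chi_m(S^{n-2}(r'))\geq\chi_m(S^{n-2}(r))$ for all $r'$ close to $r$. Choose such an algebraic $r'<r$. The sphere $S^{n-1}(r)$ contains a copy of $S^{n-2}(r')$, to which Theorem~\ref{thm:main} applies.
\end{proof}

\section{Discussion}
The proof uses only a coloring of $S_0$. So for algebraic $r$ the value $\chi_m(S^{n-1}(r))$ is attained by a finite graph with algebraic vertices. We obtain no bound on its size, and no explicit $6$-chromatic graph on a two-dimensional sphere.

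The question of Cherkashin and Voronov is left open here for transcendental $r$. The graphs above need not deform when the radius changes, so density of the algebraic numbers does not settle it. Algebraicity is essential in Sections~\ref{sec:deep} and~\ref{sec:random}. The main missing ingredient is an analog of Proposition~\ref{prop:random} over the algebraic closure of $\Q(r)$, where we have no substitute for (E) and (S). In particular, is $\chi(S^2(r))\geq5$ for some transcendental $r$?

\end{document}
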